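# Anderson localisation throughout the subwavelength band of two-dimensional resonator crystals

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a planar crystal of high-contrast resonators whose inverse material factors are independent and uniformly distributed. For every positive disorder strength, the random capacitance operator has pure point spectrum, and exponential dynamical localisation holds at all positive energies. No symmetry of the resonator is needed. At sufficiently small fixed contrast, the full acoustic transmission problem is localised on any prescribed compact range of positive subwavelength frequencies. Both results follow from a lattice theorem: in two dimensions, an arbitrarily weak uniform potential exponentially localises the entire spectrum of every real, translation-invariant, exponentially decaying hopping whose support spans the plane. The main step constructs rare resonant configurations that amplify a wave arriving from an arbitrary passive environment.

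## 1. Introduction

A wave in a weakly disordered planar medium is scattered only rarely. Scaling theory nevertheless predicts that it is trapped, whatever its frequency and however weak the disorder [AALR, JSS]. We prove this prediction for the subwavelength band of a crystal of high-contrast resonators.

Multiscale analysis [FS] and fractional moments [AM, ASFH] give localisation at large disorder or near spectral edges. For acoustic operators, localisation near gap edges goes back to [FK]. A recent OpenAI preprint [OAI] proves pure point spectrum at every disorder for the nearest-neighbour Anderson model on $\mathbb Z^2$ with uniform potentials. It does not assert exponential decay of eigenfunctions or dynamical localisation.

For resonator chains, Ammari and Qiu [AQ] exclude absolutely continuous spectrum. For crystals, Ammari, Fu, Jing, Qiu, and Uhlmann [AFJQU] localise the capacitance operator near its upper edge under a reflection symmetry, and on prescribed intervals at large disorder. At weak disorder $W$ their window has width $O(W)$. They leave open the spectral type in the interior of the band and the passage to the transmission problem. We address both questions in dimension two.

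Let $Y=(-\frac12,\frac12)^2$, and let $D\Subset Y$ be simply connected with $C^2$ boundary and with $Y\setminus\overline D$ connected. Put $D_n=D+n$. The capacitance operator $\mathsf C$ on $\ell^2(\mathbb Z^2)$ is defined by
$$\langle q,\mathsf Cq\rangle=|D|^{-1}\min\Big\{\int_{\mathbb R^2}|\nabla U|^2:\ U\in H^1(\mathbb R^2),\ U=q_n\text{ in }D_n\Big\}.$$
The inverse material factors are $m_n=1+W\xi_n$, where $W>0$ and the $\xi_n$ are independent and uniform on $[0,1]$. With $M=\operatorname{diag}(m_n)$, the reduced operator is $H_\varpi=M^{-1/2}\mathsf CM^{-1/2}$. At contrast $\delta$ and frequency $\omega$, the transmission problem [AFJQU, (1.1)] is
$$\mathcal L_\delta u:=-\varrho^{-1}\nabla\cdot(a_\delta\nabla u)=Eu,\qquad E=\frac{\omega^2}{\delta v_r^2}.\tag{1.1}$$
Here $(a_\delta,\varrho)=(\delta^{-1},m_n)$ in $D_n$ and $(a_\delta,\varrho)=(1,\delta v_r^2/v^2)$ elsewhere, with fixed wave speeds $v,v_r$.

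For a lattice operator $H$, write $\mathcal Q(x,y;I)=\sup_{|f|\le1}|\langle\delta_x,f(H)\mathbf 1_I(H)\delta_y\rangle|$. Theorem 8.1 shows that, for **every** $W>0$ and **every** $E_0>0$, the operator $H_\varpi$ satisfies
$$\mathbb E\,\mathcal Q(x,y;(E_0,\infty))\le Ce^{-c|x-y|}.\tag{1.2}$$
Its whole spectrum is therefore pure point. Corollary 8.2 treats finite clusters. Theorem 9.1 localises $\mathcal L_\delta$ itself on any compact $I\subset(0,\infty)$ when $\delta<\delta_0(W,I)$. These results rest on Theorem 2.1, which gives exponential localisation at all energies for general exponentially decaying hopping.

The scheme of Sections 4–6 is taken from [OAI]. That work introduces absorbing ports, their scattering energy, and its behaviour under Cauchy closure (Lemma 2.2 below). It also uses rare resonant cells with truncated Cauchy laws, thinned through a hierarchy of sizes. It shows that the limiting energy vanishes by means of a logarithmic profile, adaptively modified affine data, and an analytic test. We prove every step that we need and use no result of [OAI] as an input.

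The main difficulty is to obtain resonant cells for hopping of infinite range about which almost nothing is known. We construct a *monotone* family of potentials of von Neumann–Wigner type [vNW] and show that it amplifies any wave that reaches it (Section 3). We then bound the mean effect of an arbitrary local change by the flux into an absorbing box (Section 4).

Part I proves the lattice theorem. Part II applies it to the capacitance operator, finite clusters, and the transmission problem.

# Part I. The lattice problem

## 2. Absorbing configurations

We state the lattice theorem and collect the basic estimates. We write $\|\psi\|_X$ for the $\ell^2(X)$ norm and $T_X$ for the restriction of an operator to $X$. The trace and Hilbert–Schmidt norms are $\|\cdot\|_1$ and $\|\cdot\|_2$.

### 2.1. The localisation theorem

Let $T$ be convolution on $\ell^2(\mathbb Z^2)$ by a sequence satisfying
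$$t_n=t_{-n}\in\mathbb R,\qquad |t_n|\le A_0e^{-\gamma_0|n|},\qquad \{n:t_n\ne0\}\text{ spans }\mathbb R^2.\tag{2.1}$$
Its symbol is $\hat t(k)=\sum t_ne^{ik\cdot n}$. Let the $V_x$ be independent and uniform on $[-1,1]$, and put $H=T+V$. Define
$$\operatorname{dist}_\Lambda(x,y)=\min\{|x-y|,\ \operatorname{dist}(x,\Lambda^c)+\operatorname{dist}(y,\Lambda^c)\}.$$

**Theorem 2.1.** *There are $C,c>0$ such that, for every finite $\Lambda$ and $x,y\in\Lambda$,*
$$\mathbb E|H_\Lambda^{-1}(x,y)|^{1/8}\le Ce^{-c\operatorname{dist}_\Lambda(x,y)}.\tag{2.2}$$
*The constants are uniform on compact families of $T$ satisfying (2.1) with common $A_0,\gamma_0$. Consequently, for every $w>0$, the operator $T+wV$ satisfies $\mathbb E\mathcal Q(x,y;\mathbb R)\le C_we^{-c_w|x-y|}$.*

The energy has been absorbed into $t_0$. In Sections 3–6 we assume $\min|\hat t|<1$. The remaining case is treated in Section 7.

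### 2.2. Scattering matrix and energy

A *configuration* is a bounded complex potential $z_x=V_x-i\eta_x$ with $\inf\eta_x>0$. Set
$$G=(T+z)^{-1},\qquad S=1+2i\eta^{1/2}G\eta^{1/2}.$$
Since $\operatorname{Im}G=G^*\eta G$, the matrix $S$ is symmetric and unitary. For finitely supported $f$ with values in a Euclidean space, put
$$\mathcal E_x(f)=\sum_y|S_{xy}|^2|f_x-f_y|^2,\qquad \mathcal E(f)=\tfrac12\sum_x\mathcal E_x(f).$$
The associated bilinear form is $\mathcal E(f,h)$.

Change one coordinate $z_x$ to $z_x'$. The vector $u_y=\eta_y^{1/2}G_{yx}/G_{xx}$, $y\ne x$, does not depend on $z_x$. For $y,y'\ne x$,
$$S'_{yy'}-S_{yy'}=2i(G'_{xx}-G_{xx})u_yu_{y'},\qquad |G_{xx}|\sum_y|u_y|^2\le1.\tag{2.3}$$
The *$f$-cost* of the change is $|G'_{xx}-G_{xx}|\sum_y|u_y|^2|f_y-f_x|^2$.

**Lemma 2.2** (cf. [OAI]). *The energy $\mathcal E(f)$ is superharmonic in each $z_x$. A one-site change alters it by at most four times the $f$-cost.*

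*Proof.* Take $f$ scalar and let $F=\operatorname{diag}(f_y-f_x)$. By unitarity, $\mathcal E'-\mathcal E=-\operatorname{Re}\operatorname{Tr}F(S'-S)F(S'+S)^*$. With (2.3) this gives the bound. It also shows that $\mathcal E'-\mathcal E$ is the real part of a multiple of $G'_{xx}-G_{xx}$, minus $4|G'_{xx}-G_{xx}|^2\langle u,Fu\rangle^2$. Finally, $G'_{xx}$ is holomorphic in $z'_x$. ∎

A *Cauchy move* replaces $z_x$ by $z_x+\theta(\mathsf X+i)$, where $0<\theta<\eta_x$ and $\mathsf X$ is a fresh standard Cauchy variable. By the Poisson formula, it does not increase the mean of a bounded superharmonic function.

Fix a *source* $y$ and put $\psi=\eta_y^{1/2}G\delta_y$. For a finite set $B\not\ni y$, the flux absorbed in $B$ is
$$\mathsf F_B=\sum_{x\in B}\eta_x|\psi_x|^2=\eta_y\operatorname{Im}G_{yy}-\sum_{x\notin B}\eta_x|\psi_x|^2\le1.\tag{2.4}$$
Let $G^B,\psi^B$ be obtained by setting $z=-i$ on $B$, and put $J_B=\|\psi^B\|_B^2\le1$. This number depends only on the configuration outside $B$. We have
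$$\psi^B-\psi=G^B\mathbf 1_B(z+i)\psi=G\mathbf 1_B(z+i)\psi^B,\qquad\|\mathbf 1_BG^B\mathbf 1_B\|\le1.\tag{2.5}$$

### 2.3. Averaging and screening

Let $\lambda$ be uniform on $[-1,1]^n$ and $\lambda'$ uniform on $[-1-\frac1n,1+\frac1n]^n$. If $t$ is uniform on $[-\frac1n,\frac1n]$, the density of $\lambda'+t\mathbf 1$ is at least $e^{-1}$ times that of $\lambda$. Hence, for $\Phi\ge0$,
$$\mathbb E\Phi(\lambda)\le Cn\,\mathbb E\int_{|t|\le1/n}\Phi(\lambda'+t\mathbf 1)\,dt.\tag{2.6}$$
For a dissipative $n'\times n'$ matrix $Z$, the set $\{t:\|(Z+t)^{-1}\|>K\}$ has measure at most $Cn'/K$ [AENSS, Lemma 3.1]. Suppose that $z=z^0+\sum_{j\le n}\lambda_j\tau_j$, where the $\tau_j$ are nonnegative functions and $\tau=\sum\tau_j$ is supported on $n'$ sites. Then (2.6) gives
$$\mathbb P\{\|\tau^{1/2}G\tau^{1/2}\|>K\}\le Cnn'/K.\tag{2.7}$$

Next, suppose $\eta_x\ge\eta_0$ everywhere. Suppose also that $\eta_x\ge\theta$ on an annulus of width $w\ge C\log(2/\eta_0)$ separating $X$ from $X'$, where $\eta_0\le\theta\le1$. Then
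$$\|\mathbf 1_XG\mathbf 1_{X'}\|\le2\eta_0^{-1}e^{-c\theta w}.\tag{2.8}$$
Indeed, conjugate by an exponential weight of slope $c\theta$ in the middle third of the annulus. The imaginary part changes by at most $\theta/2$ on the annulus and by $Ce^{-cw}$ elsewhere. Both (2.7) and (2.8) remain true when a set of sites is deleted.

## 3. Resonant tiles

We construct a rare local configuration that amplifies every wave reaching it.

### 3.1. A monotone family of trapping potentials

**Lemma 3.1.** *There are rational linear coordinates $(x_1,x_2)$, a number $\mu\in(1,2)$, a finite set $F$, and real functions $V^0,\phi,\chi,\tau^0$ with the following properties, where $|x|=\max_j|x_j|$:*
$$\sup|V^0|<1,\qquad|\phi_x|\asymp e^{-|x|},\qquad|\chi_x|\le Ce^{\mu|x|}|\phi_x|,\qquad\tau^0_x\asymp e^{\mu|x|},$$
$$(T+V^0)\phi=0,\qquad(T+V^0)\chi=\tau^0\phi\quad\text{outside }F.$$
*The kernels of $T$ and of $(T_X-i)^{-1}$ are $O(e^{-10|x-y|})$, uniformly in $X$.*

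*Proof.* Put $v=\nabla\hat t(k)$, $e=v^\perp$, and $b=e\cdot\nabla^2\hat t(k)e$. The analytic function $b$ is not identically zero. Otherwise the regular level curves would be segments, which extend to full lines by analyticity. Lines at different levels cannot meet, so $\hat t$ would be constant in one direction, contrary to (2.1).

Choose $k\in2\pi\mathbb Q^2$ with $|\hat t(k)|<1$ and $b\ne0$. The phase $\Theta=k\cdot x+\alpha$ takes finitely many values modulo $2\pi$. Choose $\alpha$ so that $\sin\Theta\cos\Theta\neq0$, and then $\mu\in(1,2)$ so that $\mu\cos^2\Theta<1$.

For small $\kappa$, take rational linear forms $s,s'$ with
$$\nabla s=\kappa e+O(\kappa^3),\qquad\nabla s'=\kappa^{5/2}v/|v|^2+O(\kappa^3).$$
Set $x_1=s+s'$ and $x_2=s-s'$, so that $|x|=|s|+|s'|$. The kernel bounds follow from (2.1) and the Combes–Thomas estimate when $\kappa$ is small.

Let $g=\operatorname{sech}s\operatorname{sech}s'$, $\phi=g\cos\Theta$, and $V^0=-T\phi/\phi$. For the smooth amplitudes $h(s,s')$ used below, Taylor's formula gives
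$$T(he^{i\Theta})=e^{i\Theta}\big(\hat t(k)h-\tfrac12\kappa^2b\,h_{ss}-i\kappa^{5/2}h_{s'}+O(\kappa^3)\big),$$
with the error relative to the exponential envelope of $h$. In particular, $V^0=-\hat t(k)+O(\kappa)$.

Take $\chi_1=g^{-\mu}\phi$ and $\chi_2=\tanh s'\,\cosh^\mu s'\;g\sin\Theta$. Since $\phi(T+V^0)\chi_j=\phi T\chi_j-\chi_jT\phi$, we find
$$\frac{(T+V^0)\chi_1}{\phi}=\tfrac12\mu b\kappa^2g^{-\mu}h_1,\qquad\frac{(T+V^0)\chi_2}{\phi}=\kappa^{5/2}\cosh^\mu s'\;h_2,$$
where
$$h_1=(2-\mu)\tanh^2s-\operatorname{sech}^2s+O(\kappa^{1/2}),$$
$$h_2=(1-\mu\cos^2\Theta)\tanh^2s'-\cos^2\Theta\operatorname{sech}^2s'+O(\kappa^{1/2}).$$
Fix $\kappa$ small. Both functions are bounded. For some $s_0$, we have $h_1\ge c$ when $|s|\ge s_0$ and $h_2\ge c$ when $|s'|\ge s_0$.

A linear combination $\chi$ of $\chi_1,\chi_2$ has quotient $\cosh^\mu s'\,(h_1\cosh^\mu s+Kh_2)$. For a large fixed $K$, this is comparable to $g^{-\mu}$ when $|s'|\ge s_0$. The same holds when $|s'|\le s_0$ and $|s|$ is large. Let $F$ be the remaining finite set, and put $\tau^0=1$ there. ∎

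We use these coordinates through Section 6. Choose $r_0$ so that $2r_0\mathbb Z^2$ consists of lattice points, and let $r\in r_03^{\mathbb N}$ be large. A *tile* of radius $r$ is a translate of $Q=[-r,r)^2$ by $2r\mathbb Z^2$. It consists of nine tiles of radius $r/3$.

Put $R=r^7$. The letter $P$ denotes a fixed power of $r$, which may change from line to line. **All configurations at radius $r$ have $\eta_x\ge e^{-r^6}$.**

On $Q$, let $\rho(x)=r-|x|$ be the depth and put $\tau=e^{-\mu r}\tau^0\asymp e^{-\mu\rho}$. Consider
$$V_x=V^0_x+c_0\big(\lambda\tau_x+e^{-3\rho(x)}\zeta_x\big),\tag{3.1}$$
with $\lambda,\zeta_x$ independent and uniform on $[-1,1]$. The constant $c_0$ is so small that $|V_x|\le1-c_0$. Put $\gamma=\gamma_r=e^{-2r}$ and define two laws:

- $\nu^{\rm o}$ is the law of $V-i\gamma\mathbf 1_F$;
- $\nu^{\rm c}$ is the law of $V+\gamma\mathsf X\mathbf 1_F$, where the $\mathsf X_a$ are independent Cauchy variables conditioned on $\gamma|\mathsf X_a|\le c_0$.

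Under both laws, the real potential has density at most $e^{Cr^3}$ relative to the uniform law $\mathsf u$ on $[-1,1]^Q$. We translate these objects to every tile.

### 3.2. Amplification

**Lemma 3.2.** *Let $B$ be a box of radius at most $2R^2$, and let $Q\subset B$ be a tile of radius $r$ or $r/3$ with $\operatorname{dist}(Q,B^c)\ge R/2$. Fix a source and a configuration outside $B$ with $J:=J_B\ge e^{-R}$, and fix absorptions $\eta_x\le e^{-r^4}$ in $B$. Suppose that, for uniform real potentials in $B$,*
$$\mathbb P\{\|\psi\|_Q^2\ge J/P\}\ge1/P.$$
*If the uniform law on $Q$ is replaced by $\nu^{\rm o}$, then $\sum_{a\in F}\mathbb E|\psi_a|^2\ge e^{cr}J$.*

*Proof.* We write the proof for radius $r$. Hopping terms between the vicinity of $Q$ and $B^c$ contribute $O(e^{-3R})$ and are omitted.

*Step 1: the wave is present near $\partial Q$.* By (2.7), we may add $\|\mathbf 1_BG\mathbf 1_B\|\le P$ to the assumed event. Then (2.5) and the twice iterated resolvent identity give
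$$J_Q\ge J/P,\qquad\|\mathbf 1_BG^Q\mathbf 1_B\|\le P,\qquad\|\psi^Q\|_B^2\le PJ.\tag{3.2}$$
Thus (3.2) has probability at least $1/P$, and it does not depend on the potential in $Q$.

Solving the equation in $Q$ with $(T_Q-i)^{-1}$ gives $|\psi^Q_x|\le Pe^{-9\rho(x)}J^{1/2}$. Hence some site $b$ of depth $O(\log r)$ has $|\psi^Q_b|\ge J^{1/2}/P$. In the same way, $|G^Q_{bx}|\le Pe^{-9\rho(x)}$ on $Q$.

Now sample $Q$ from $\nu^{\rm o}$, and put $\tau=1$, $\rho=0$ on $B\setminus Q$. Apply (2.7) to $\lambda$ and the variables in $B\setminus Q$. With probability at least $1/P$, we have both (3.2) and
$$|G_{xx'}|\le Pe^{\mu(\rho(x)+\rho(x'))/2}\qquad(x,x'\in B).\tag{3.3}$$
By a union bound, we may also require (3.3) for the Green functions with any one sub-box deleted. Call such a configuration *regular*.

In a regular configuration, the two identities in (2.5) give
$$\sum_{x\in Q}e^{-9\rho(x)}|\psi_x|\ge J^{1/2}/P,\qquad|\psi_x|\le Pe^{\rho(x)}J^{1/2}.$$
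So some $x_0\in Q$ of depth $O(\log r)$ satisfies
$$|\psi_{x_0}|\ge J^{1/2}/P.\tag{3.4}$$

*Step 2: slightly deeper sites couple strongly to $F$.* Put $\tilde\phi=(\phi-c_0\lambda e^{-\mu r}\chi)\mathbf 1_Q$ and $w=(T+z)\tilde\phi$. By Lemma 3.1, the terms of first order in $\lambda$ cancel outside $F$.

On $Q\setminus F$, the quadratic term is $O(e^{-r+(1-2\mu)\rho})$. The noise, cutoff, and absorption terms are $O(e^{-r-2\rho})$. Therefore
$$|w|\le Ce^{-\mu r}\ \text{ on }F,\qquad|w|\le Pe^{-r-\rho}\ \text{ on }B\setminus F.$$
Evaluate $\tilde\phi=Gw$ at a site $x'$ of large depth $m$. By (3.3),
$$ce^{m-r}\le Pe^{\mu m/2-r}+Ce^{-\mu r}\max_{a\in F}|G_{ax'}|.$$
Since $\mu<2$, for $m\ge C\log r$ we obtain
$$\max_{a\in F}|G_{ax'}|\ge ce^{(\mu-1)r}.\tag{3.5}$$

*Step 3: joining the two sites.* Using two independent nonzero hops of $T$, choose a path $x_0,\dots,x_l=x'$ to such a site, with $l=O(\log r)$. Let $N$ be the box of radius $C'\log r$ about $x_0$.

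Eliminating $N^c$ gives $G_{NN}=(z_N+T_N-Z)^{-1}$, where $Z$ does not depend on $V_N$. By (3.3) with $N$ deleted, $\|Z\|\le P$. If $C'$ is large, also $|Z_{x_jx_{j+1}}|\le\frac12|t_{x_j-x_{j+1}}|$.

Put $\Delta=\det(z_N+T_N-Z)$, $p_x=\Delta\psi_x$, and $p_{xx'}=\Delta G_{xx'}$. These polynomials in $V_N$ are affine in each variable. Let $\|p\|$ be the sum of the moduli of the coefficients. For such polynomials, $\|p\|\|q\|\le4^{|N|}\|pq\|$ by Mahler's inequality.

Write $\Pi=\exp(C\log^3r)$. Then $\|\Delta\|\le\Pi$, and $|\Delta|\ge\Pi^{-1}$ at the regular configuration by (3.3). Thus (3.4) and (3.5) give
$$\|p_{x_0}\|\ge J^{1/2}/\Pi,\qquad\|p_{ax'}\|\ge e^{(\mu-1)r}/\Pi\quad\text{for some }a\in F.$$
The leading coefficient of $p_{x_{j+1}x_j}$ is $-(T-Z)_{x_{j+1}x_j}$, so its norm is at least $c$.

For $x\in N$ and any site $x''$, the identity $\partial_{V_x}\psi_{x''}=-G_{x''x}\psi_x$ reads
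$$p_{x''}\partial_{V_x}\Delta-\Delta\,\partial_{V_x}p_{x''}=p_{x''x}p_x.$$
Hence $\|p_{x''}\|\ge\|p_{x''x}\|\|p_x\|/\Pi$. Apply this along the path, and then from $x'$ to $a$:
$$\|p_a\|\ge J^{1/2}\exp\big((\mu-1)r-C\log^4r\big).$$

Given $\lambda$ and the variables outside $N$, those in $N$ are independent and uniform on intervals of length at least $1/P$. The conditional mean of $|\psi_a|^2=|p_a/\Delta|^2$ is therefore at least $\|p_a\|^2/\Pi$.

There are at most $P$ choices of $(x_0,a)$. For one of them, the conditioning data admit a regular completion with that choice with probability at least $1/P$. This proves the lemma. ∎

## 4. Removal of the absorption

Cauchy moves remove absorption without increasing the mean energy, but they leave the support of the uniform law. We show that correcting this has a small relative cost.

### 4.1. Admissible laws

For $e^{-r^6}\le\eta\le e^{-r^4}$, let $\pi_\eta=\pi^r_\eta$ be the probability measure
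$$\mathsf u+\frac\eta\gamma(\nu^{\rm o}-\nu^{\rm c}),\qquad\text{translated by }-i\eta\text{ at every site}.$$
More generally, a tile law is *admissible of strength $\eta$* if, before this translation, it has the following properties.

1. Any further absorption is that of $\nu^{\rm o}$, on the tile or on some of its nine subtiles. The part without further absorption has density in $[1-e^{-r^4/2},1]$ relative to $\mathsf u$. The other parts have density at most $e^{-r^4/2}$.
2. Either it dominates $\frac{\eta}{2\gamma_r}\nu^{\rm o}$, or it dominates $\frac\eta{2\gamma_{r/3}}\nu^{\rm o}\otimes\mathsf u$ for each subtile.

Distinct tiles are always independent. Since $1-|S_{xx}|^2\le4\eta_x\operatorname{Im}G_{xx}$, averaging over $V_x$ in a tile with law $\pi_\eta$ gives
$$\mathbb E(1-|S_{xx}|^2)\le C\eta+\eta/\gamma\le e^{3r}\eta.\tag{4.1}$$

### 4.2. The cost of a local change

**Lemma 4.1.** *Let $X\subset B$ be boxes made of tiles, of radius at most $2R^2$. Let the tiles in $B\setminus X$ be admissible, and fix everything else, including a source outside $B$.*

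*(i) If $z=-i$ on $X$, then $\mathbb E\mathsf F_B\le PJ_B$. In particular, $\mathbb EJ_X\le PJ_B$.*

*(ii) If $\operatorname{dist}(X,B^c)\ge R/2$, then $\mathbb E\mathsf F_B\le PJ_B+e^{-cR}$ for arbitrary values on $X$.*

*Proof.* By property 1, it suffices to treat uniform real potentials with a fixed absorption pattern. By (2.4), $\mathsf F_B$ is a bounded nonnegative superharmonic function of a common shift $t$ on $B\setminus X$. So (2.6) and the Poisson formula bound its mean by $P$ times the mean of its value at $t=-i$.

In case (i), the potential on $B$ is now bounded and has absorption at least one. Then $\|\mathbf 1_BG\mathbf 1_B\|\le1$, and (2.5) gives $\mathsf F_B\le CJ_B$.

In case (ii), first replace the values on $X$ by $-i$. Let $\tilde G$ be the Green function with $X$ deleted. Outside $X$ we have $G=\tilde G+\tilde GTG_{XX}T\tilde G$, with $\|G_{XX}\|\le e^{r^6}$. By (2.8) and (2.4), the replacement changes $\mathsf F_B$ by at most $e^{-cR}$. ∎

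**Proposition 4.2.** *Suppose that all tiles within distance $3R^2$ of a tile $Q$ are admissible of strength at least $\eta/4$. Fix two configurations of $Q$ that differ at one site $x$. The mean $f$-cost of this change, over the other tiles, is at most*
$$\frac{e^{-cr}}\eta\Big(\sum_{|a-x|\le2R^2}\mathbb E\mathcal E_a(f)+\operatorname{Lip}(f)^2\Big).$$
*In this expression $Q$ is sampled from its admissible law.*

*Proof.* By (2.3), sources with $|y-x|\le2R^2$ contribute at most $P\operatorname{Lip}(f)^2$. By (2.8), those with $|y-x|\ge e^{3r^6}$ contribute at most $\operatorname{Lip}(f)^2$. For the remaining sources, errors of size $e^{-cR}$ can be summed. Fix such a source.

For $1\le j\le R$, let $B_j$ be a box of tiles about $Q$ of radius $jR+O(r)$. Write $J_j=J_{B_j}$, and let $\mathcal F_j$ be generated by the configuration outside $B_j$.

*Reduction to $J_1$.* If absorption $\theta\asymp|G_{xx}|^{-1}$ is added at $x$, the flux absorbed there is at least $c|G_{xx}||u_y|^2$. Sum Lemma 4.1(ii) over dyadic $\theta\in[e^{-R},e^R]$. The case $|G_{xx}|<e^{-R}$ is negligible. For each of the two configurations we obtain
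$$\mathbb E|G_{xx}||u_y|^2\le P\,\mathbb EJ_1+e^{-cR}.\tag{4.2}$$

*Finding a layer that the wave penetrates.* Let $P_0$ be the factor in Lemma 4.1(i), and put $P_1=16P_0$. Define
$$\mathcal G_j=\big\{\mathbb P(J_{j-1}\ge J_j/P_1\mid\mathcal F_j)\ge1/P_1\big\}\in\mathcal F_j.$$
Outside $\mathcal G_j$, the Cauchy–Schwarz inequality gives
$$\mathbb E(J_{j-1}^{1/2}\mid\mathcal F_j)\le\big(P_1^{-1/2}+(P_0/P_1)^{1/2}\big)J_j^{1/2}\le\tfrac12J_j^{1/2}.$$
Iterate, using $J_1\le J_1^{1/2}$ and $J_R\le1$. The event on which every $\mathcal G_j$ fails contributes at most $e^{-cR}$ to $\mathbb EJ_1$. Lemma 4.1(i) therefore yields
$$\mathbb EJ_1\le P\sum_{j\ge2}\mathbb E[J_j;\ \mathcal G_j,\ J_j\ge e^{-R}]+e^{-cR}.\tag{4.3}$$

*Amplification.* By (2.5), $\|\psi\|^2_{B_{j-1}}\ge cJ_{j-1}$. On $\mathcal G_j$, some tile or subtile in $B_{j-1}$ to which property 2 applies thus satisfies the hypothesis of Lemma 3.2. Property 1 permits the passage to uniform laws.

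Under $\nu^{\rm o}$ we have $|S_{ay}|^2\ge4\gamma|\psi_a|^2$ for $a\in F$, and this law carries weight at least $\eta/(8\gamma)$. Hence each expectation on the right of (4.3) is at most
$$e^{-cr}\eta^{-1}\sum_{|a-x|\le2R^2}\mathbb E|S_{ay}|^2.$$
Multiply by $|f_y-f_x|^2\le2|f_y-f_a|^2+P\operatorname{Lip}(f)^2$ and sum over $y$. ∎

### 4.3. Thinning

A *step* is a pair of admissible laws, of strengths $\eta$ and $\tilde\eta\in[\eta/2,\eta]$, with the following property. A sample of the first can be turned into a sample of the second by Cauchy moves, followed with probability at most $P\eta$ by a *correction*, that is, an arbitrary change in the tile.

**Lemma 4.3.** *(i) The pair $(\pi_\eta,\pi_{\tilde\eta})$ is a step.*

*(ii) For $\eta=e^{-20(r/3)^5}$, a chain of $O(r^5)$ steps leads from $(\pi_\eta^{r/3})^{\otimes9}$ to $\pi^r_{\exp(-r^5)}$.*

*Proof.* (i) If the absorption $\gamma\mathbf 1_F$ is present, remove it by Cauchy moves with probability $1-\tilde\eta/\eta$. The resulting law differs from $\nu^{\rm c}$ by $O(\gamma)$ in total variation, and it has weight at most $\eta/\gamma$.

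Then remove absorption $\eta-\tilde\eta$ at every site by Cauchy moves. Such a move changes a uniform law on an interval of length $h$ by $O(h^{-1}\eta\log(1/\eta))$. The resonant laws are mixtures of products of uniform laws with $h\ge ce^{-3r}$, and their weight is at most $\eta/\gamma$. The result is therefore within $P\eta$ of $\pi_{\tilde\eta}$. A maximal coupling supplies the correction.

(ii) Let $\pi(\eta_1,\eta_2)$ be
$$\mathsf u+\frac{\eta_1}{\gamma_r}(\nu^{\rm o}-\nu^{\rm c})+\frac{\eta_2}{\gamma_{r/3}}\sum_{\text{subtiles}}(\nu^{\rm o}-\nu^{\rm c})\otimes\mathsf u,$$
translated by $-i\max(\eta_1,\eta_2)$. The initial law is within $C\eta$ of $\pi(\gamma_r\eta,\eta)$. Halve $\eta_2$ as in (i) until it is at most $\gamma_r^2\eta$. The law is then within $C\gamma_r\eta$ of $\pi^r_{\gamma_r\eta}$. Continue by (i). ∎

A *thinning* of a finite set $\Omega$ of tiles consists of at most $R$ rounds. In each round, every tile of $\Omega$ keeps its law or makes a step. At the start of each round, all tiles within $3R^2$ of any $Q\in\Omega$ must be admissible, with at least half the strength of $Q$.

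We can run a whole region through a chain of steps by letting the number of steps fall by one every $3R^2$ outside it. This *ramp* has width at most $P$. Similarly, call a profile $(\eta_Q)$ *slowly varying* if it changes by at most a factor two over distance $3R^2$. Two such profiles $\eta^1\le\eta^0$ that agree outside a finite set are joined by the thinning $\max(\eta^1,2^{-n}\eta^0)$.

**Proposition 4.4.** *A thinning admits a coupling of its initial and final configurations $z^0,z^1$, independent across tiles, with the following property. Let $\Phi(z^0,z)$ be bounded and superharmonic in each $z_x$, $x\in\Omega$. Suppose that one-site changes in $\Omega$ alter it by at most $K$ times their $f$-cost. Then*
$$\mathbb E\Phi(z^0,z^1)\le\mathbb E\Phi(z^0,z^0)+Ke^{-cr}\big(\mathbb E\mathcal E^0(f)+|\Omega|\operatorname{Lip}(f)^2\big),$$
*where $\mathcal E^0$ is the initial energy. In particular, this applies to $\Phi=\mathcal E(f)$.*

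*Proof.* In each round, update the tiles at independent uniform times in $[0,1]$. Carry out corrections one site at a time. Cauchy moves do not increase $\mathbb E\Phi$, so it suffices to bound the total mean cost $\mathsf c$ of the corrections.

Given the times, the tiles are independent and Proposition 4.2 applies. In its bound the tile being updated may have either its old or its new law. Its factor $\eta^{-1}$ is cancelled by the probability $P\eta$ of a correction. Sum over the tiles and integrate over time to obtain
$$\mathsf c\le e^{-cr}\big(\sup_t\mathbb E\mathcal E^t(f)+|\Omega|\operatorname{Lip}(f)^2\big).$$
The supremum is finite, and by Lemma 2.2 it is at most $\mathbb E\mathcal E^0(f)+4\mathsf c$. Absorb the last term. ∎

## 5. A bound on the conductivity

We apply thinning to affine data. When every tile has law $\pi^r_\eta$, define
$$\sigma^j_r(\eta)=\frac1{8r^2}\sum_{x\in Q}\sum_y\mathbb E|S_{xy}|^2(x_j-y_j)^2,\qquad\sigma_r=\sigma_r^1+\sigma_r^2.$$
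These numbers are finite by (2.8). From now on put
$$\eta=e^{-r^5},\qquad\ell=\eta^{-2},\qquad s_r=\sigma_r(\eta).$$

**Proposition 5.1.** *The sequence $s_r$ is bounded, and*
$$\sigma^j_r(\eta^{20})\le\sigma_r^j(\eta)+e^{-cr},\qquad s_{3r}\le\sigma_r(\eta^{20})+e^{-cr}.\tag{5.1}$$
*In particular, $s_r$ converges.*

*Proof.* Take $j=1$ and
$$f^N(x)=\big(\min\{N-|x_1|,\ N^2-|x_2|\}\big)_+.\tag{5.2}$$
Its gradient is $(\pm1,0)$ on all but a vanishing fraction of its support. If the tiles within distance $N$ of the support have a common law, (2.8) shows that $\mathbb E\mathcal E(f^N)/(4N^3)$ tends to the corresponding $\sigma^1$.

Apply Proposition 4.4 to the chains of Lemma 4.3, with $|\Omega|=O(N^3)$, and let $N\to\infty$. This gives (5.1) with an additional factor $1+e^{-cr}$ on the right. The errors are summable over $r\in r_03^{\mathbb N}$, so $s_r$ is bounded and the factor can be dropped. ∎

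In a region with law $\pi_\eta$, (2.8) bounds matrix elements over distances greater than $\ell$ by $e^{-c/\eta}$. It bounds their dependence on tiles at such distances in the same way. We call errors of this size *negligible*.

Let $f$ be bounded and supported in a box of radius $\eta^{-C}$. Suppose that the tiles within $4\ell$ of the set where $f$ varies have law $\pi_\eta$. Then
$$\mathbb E\mathcal E(f)\le Cs_r\int\sup_{|y-x|\le2\ell}|\nabla f(y)|^2\,dx+e^{-r}.\tag{5.3}$$

## 6. Vanishing of the conductivity

We show that $s_r\to0$ faster than every power of $r$. The use of dimension two that is essential here is the vanishing capacity of wide annuli.

### 6.1. Inclusions

Put $L=\eta^{-7}$. Call a tile *lossy* if its law is $\pi_\eta$, and *closed* if its law is $\pi_{\eta^{20}}$. Fix $1<b_1<b_2<b_3<b_4$ and define, rounded to tiles,
$$\mathsf I=\{|x|\le L\},\qquad\mathsf W=\{b_1L\le|x|\le b_2L\},\qquad\mathsf O=\{|x|\ge b_3L\}.$$
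Start with lossy tiles in $|x|\le b_4L$ and any slowly varying profile beyond. First close the two gaps between these sets, placing the ramps inside the sets. This gives the *wall state*. Then close $\mathsf W$, which gives the *final state*.

We use three fixed Lipschitz functions of $x/L$, supported in $|x|<b_4L$:

- $f=x_j/L$ on a neighbourhood of $\{|x|\le b_3L\}$;
- $h=f$ on $\mathsf I$, and $h=0$ for $|x|\ge\min(2,b_1)L$;
- $g=1$ on $\mathsf W$, and $g=0$ on $\mathsf I\cup\mathsf O$.

By (5.3) and Proposition 4.4, in both states the mean energy of each is at most $Cs_r$ times its Dirichlet integral, plus $e^{-cr}$.

Let $\mathsf d$ be the sum of $1-|S_{xx}|^2$ over the closed sites between $\mathsf I$ and $\mathsf O$. By (4.1), $\mathbb E\mathsf d\le\eta$.

Let $A$ be the block of $S$ on $\mathsf I\cup\mathsf O$. It is a symmetric contraction and is holomorphic in the wall coordinates. By (2.3), a one-site change in $\mathsf W$ changes $A$ in trace norm by twice the $g$-cost. In the wall state, $\|A_{\mathsf{IO}}\|_1$ is negligible and
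$$\beta:=\operatorname{Tr}(1-A^*A)\le\mathcal E(g)+\mathsf d.\tag{6.1}$$
Let $U$ be the block-diagonal unitary factor in a polar decomposition of $A_{\mathsf{II}}\oplus A_{\mathsf{OO}}$ in the wall state. It exists because both blocks are symmetric. In that state $\|1-U^*A\|_1\le\beta$, up to a negligible error.

Finally, let $\mathcal E^\circ=\frac12\sum_{|x|\le L-4\ell}\mathcal E_x(f)$. Up to negligible errors, this is the same in both states and is at most the energy $\mathcal E_{\mathsf I}$ of $f$ between sites of $\mathsf I$. Its summands are $O(\ell^2/L^2)$ and have dependence range $O(\ell)$, again up to negligible errors. Its variance is thus $O(\ell^6/L^2)$, and
$$\mathbb E|\mathcal E^\circ-4\sigma_r^j(\eta)|\le C\eta.\tag{6.2}$$

**Lemma 6.1.** *Suppose that, for every profile beyond $b_4L$, there is a function $\lambda\in[-1,1]$ of the final state with $\mathbb E[\mathcal E(f+\lambda h)-\mathcal E(f)]\le-q$. Then*
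$$\sigma^j_r(\eta^{20})\le\sigma^j_r(\eta)-\frac q{4b_4^2}+e^{-cr}.$$

*Proof.* Pack the affine parts of (5.2) with squares of radius $b_4L$, and bring each to its final state. By Proposition 4.4, this increases the mean energy per unit area by at most $e^{-cr}$.

Put $\tilde f=f^N+\sum_i\pm L\lambda_ih_i$, with the sign of the local slope. Interactions between different $h_i$ are negligible, so each square lowers the mean energy by $qL^2$.

Now close all tiles within distance $N$ of the support, keeping $\tilde f$ fixed. The $\tilde f$-cost is at most a constant times the cost of the deterministic vector-valued function $(f^N,(Lh_i)_i)$. This function has bounded Lipschitz constant and bounded mean energy per unit area. Proposition 4.4 again gives an error $e^{-cr}$ per unit area.

At the end, (4.1) bounds the mean energy of $\tilde f-f^N$ per unit area by $CL^2e^{3r}\eta^{20}\le\eta$. We may therefore replace $\tilde f$ by $f^N$ and let $N\to\infty$. ∎

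### 6.2. An analytic test

For finitely supported real $w$, define
$$\mathsf D_w(A)=\det\Big(\tfrac12U^*(A+e^{iw}Ae^{-iw})\Big)^2.$$
This is the squared determinant of a contraction. It is holomorphic in $A$, bounded by one, and $2$-Lipschitz in trace norm.

**Lemma 6.2.** *Suppose $\beta=\operatorname{Tr}(1-A^*A)\le\frac12$ and $\|w\|_\infty$ is small. Put $q=\|[w,A]\|_2$. Then $|\mathsf D_0|\ge1-\beta$ and*
$$\mathsf D_w=\mathsf D_0\exp\Big(-\tfrac14q^2+O\big((\|w\|_\infty+\beta)q^2+\beta\|w\|_\infty q\big)\Big).$$

*Proof.* We have $|\mathsf D_0|=\det A^*A$, and $A$ is invertible by symmetry. The operator $Z=A^{-1}e^{iw}Ae^{-iw}$ has determinant one. Hence
$$\mathsf D_w/\mathsf D_0=\det\big(1+\tfrac14Z^{-1}(Z-1)^2\big).$$
With $X=A^{-1}[w,A]$, we have $\|Z-1\|\le C\|w\|_\infty$ and $\|Z-1-iX\|_2\le C\|w\|_\infty q$. The logarithm of the determinant is thus $-\frac14\operatorname{Tr}X^2+O(\|w\|_\infty q^2)$. Finally, $\|A^{-1}-A^*\|_2\le C\beta$ gives $\|X-X^*\|_2\le C\beta\|w\|_\infty$ and $\|X\|_2^2=(1+O(\beta))q^2$. ∎

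**Proposition 6.3.** $\lim s_r=0$.

*Proof.* Otherwise there is $\sigma_0>0$ such that, for each large $r$, $\sigma^j_r(\eta)\ge\sigma_0$ for some $j$. Take $(b_1,\dots,b_4)=(K,2K,2K^2,4K^2)$, and let $g$ be linear in $\log|x|$ across both gaps. Its Dirichlet integral is $O(1/\log K)$.

Fix a small $\epsilon$ depending on $\sigma_0$, and then a large $K$. By (6.1) and (6.2), with probability at least $\frac12$ the wall state satisfies
$$\beta\le\epsilon,\qquad\mathcal E_{\mathsf I}\ge\sigma_0,\qquad\mathcal E(f)\le C_K.$$

For a small $\alpha$ depending on $K$, put
$$\Psi=\mathsf D_{\alpha(f+h)}-\mathsf D_{\alpha(f-h)}.$$
In the wall state both determinants factorise over $\mathsf I$ and $\mathsf O$, up to a negligible error. Their factors on $\mathsf O$ agree. On $\mathsf I$ the two functions are $2\alpha f$ and $0$. On the event above, Lemma 6.2 shows that the ratio of the factors on $\mathsf I$ is
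$$\exp\Big(-2\alpha^2\mathcal E_{\mathsf I}\big(1+O(\alpha+\epsilon+\epsilon\sigma_0^{-1/2})\big)\Big).$$
It also shows that $|\mathsf D_{\alpha(f-h)}|\ge\frac12$. Hence $\mathbb E|\Psi|\ge c\alpha^2\sigma_0$ in the wall state.

The function $-|\Psi|$ is superharmonic in each wall coordinate. By Proposition 4.4 with the function $g$, the lower bound persists in the final state, up to $e^{-cr}$.

In the final state $\beta\le\mathsf d$, which is at most $\alpha$ with probability $1-o(1)$. Lemma 6.2 now gives
$$\mathbb E|\Psi|\le C\alpha^2\,\mathbb E|\mathcal E(f,h)|+C_K\alpha^3+o(1).$$
For small fixed $\alpha$ and large $r$, it follows that $\mathbb E|\mathcal E(f,h)|\ge c\sigma_0$.

Since $\mathbb E\mathcal E(h)\le C$, the choice $\lambda=-c'\operatorname{sgn}\mathcal E(f,h)$ satisfies Lemma 6.1 with $q>0$ independent of $r$. By (5.1), $s_{3r}\le s_r-c''$ for all large $r$. This is impossible. ∎

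### 6.3. The rate

**Theorem 6.4.** *For every $n$, $s_r=O(r^{-n})$.*

*Proof.* Take $b_i=1+i\epsilon$ and put $\bar s=s_r+e^{-cr}$. Then $\mathbb E\mathcal E(g)\le C\bar s/\epsilon$.

Let $X=1-U^*A$, so that $\operatorname{Re}X\ge0$. For $\theta>0$, the function $\Phi=\log|\det(1+X/\theta)|$ is harmonic in each wall coordinate. It is $\theta^{-1}$-Lipschitz in trace norm, and
$$\tfrac12\log(1+\|X\|_2^2/\theta^2)\le\Phi\le\|X\|_1/\theta.$$
Use the upper bound in the wall state, then Proposition 4.4, and then the lower bound in the final state. Take $\theta^2=\bar s$. Since $U$ is block diagonal, $\|A_{\mathsf{IO}}\|_2\le\|X\|_2$, and we obtain
$$\mathbb E\min\{\bar s,\|A_{\mathsf{IO}}\|_2^2\}\le C\bar s^{3/2}/\epsilon.\tag{6.3}$$

The function $f-h$ vanishes on $\mathsf I$ and equals $f$ on $\mathsf O$. Therefore
$$\mathcal E(f-h)-\mathcal E(f)\le-\mathcal E_{\mathsf I}+C\|A_{\mathsf{IO}}\|_2^2+C\mathsf d.$$
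Choose the better of $\lambda=-1$ and $\lambda=0$. By (6.2) and (6.3), Lemma 6.1 applies with $q=4\sigma_r^j(\eta)-C\bar s^{3/2}/\epsilon-C\eta$. Summing over $j$ and using (5.1) gives
$$s_{3r}\le C\epsilon s_r+C\bar s^{3/2}/\epsilon+e^{-cr}.$$
By Proposition 6.3, $s_{3r}\le C\epsilon s_r+e^{-cr}$ for all large $r$. Since $\epsilon$ is arbitrary, the theorem follows. ∎

## 7. Exponential localisation

We convert Theorem 6.4 into an initial-scale estimate and iterate it. We return to the original coordinates and put $\Lambda_L=[-L,L)^2\cap\mathbb Z^2$.

### 7.1. An initial estimate

**Proposition 7.1.** *Assume only (2.1). For every $n$, there is a sequence of $L\in3\mathbb N$ tending to infinity along which, with probability tending to one,*
$$\|\varphi\|_{\Lambda_{2L}}\le L^5\|H\varphi\|_{\Lambda_{3L}}+L^{-n}\|\varphi\|\qquad\text{for all }\varphi\in\ell^2.\tag{7.1}$$

*Proof.* First suppose $\min|\hat t|<1$. Take
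$$L=\eta^{-7}+O(1),\qquad n'=2n+20,\qquad m=\lceil n'\log_2L\rceil=O(r^5),\qquad\eta'=L^{-n'-20}.$$
Let $\hat G$ be the Green function for $z=V-i\eta'$ on $\Lambda_{3L}$ and $z=-i$ elsewhere. By (2.7), its block on $\Lambda_{3L}$ has norm at most $L^5$, except with probability $C/L$.

Fix a real unit vector $u$ supported in $\Lambda_{2L}$, and put $\Sigma=\langle u,\hat Gu\rangle$. Let $\Lambda^i=\Lambda_{2L+iL/m}$. Let $\Sigma_i$ be obtained from $\Sigma$ by independently resampling the potentials outside $\Lambda^i$. With $\lambda_i=2^{1-i}L^5$, put
$$p_i=\mathbb P\{|\Sigma-\operatorname{Re}\Sigma_i|>\lambda_i\}.$$
Then $p_0\le C/L$. We claim that
$$p_i\le p_{i-1}+C\varepsilon,\qquad\varepsilon:=ms_r+e^{-cr}.\tag{7.2}$$

*A matched port.* The point $w=\operatorname{Re}\Sigma_{i-1}+i\lambda_{i-1}$ is independent of the original potentials outside $\Lambda^{i-1}$. Add a site $*$ with potential $\bar w$, coupled to the lattice by $u$. Its reflection coefficient is
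$$\zeta=S_{**}=\frac{\Sigma-w}{\Sigma-\bar w}.$$
Proposition 4.4 applies with $*$ as one more source, placed at the origin. In (2.8) we take the weights constant on $\Lambda_{2L}\cup\{*\}$.

*An auxiliary thinning.* Divide $\Lambda^i\setminus\Lambda^{i-1}$ into five equal annuli. Give the middle three the law $\pi_\eta$, including ramps, and the other two the law $\pi_{\eta'}$. Tiles not contained in $\Lambda^i\setminus\Lambda^{i-1}$ keep their original values.

Let $g$ fall from $1$ to $0$ across the third annulus, with $g_*=1$. By (5.3), $\mathbb E\mathcal E(g)\le C\varepsilon$. Thin to strength $\eta'$ everywhere except in a wall inside the fourth annulus. The energy bound persists.

In this wall state, the flux from $*$ to the sites where $g=0$ is at most $\mathcal E(g)$. At any other site $y$,
$$|S_{*y}|^2\le4\eta_y\lambda_{i-1}^{-1}|(Gu)_y|^2,$$
where $G$ is the Green function without $*$. By (2.7), these terms sum to at most $1/L$, except with probability $C/L$. Hence the reflection coefficient $\zeta_0$ of the wall state satisfies $\mathbb E(1-|\zeta_0|^2)\le C\varepsilon$.

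By (2.8), setting the real potentials outside $\Lambda^i$ to zero changes $\zeta_0$ negligibly. We use this version of $\zeta_0$.

*Closing the wall.* Apply Proposition 4.4 to the harmonic function $-\operatorname{Re}(\bar\zeta_0\zeta)$. By (2.3), its changes are at most twice the $g$-cost. The final law is within $1/L$ in total variation of the law defining $\hat G$. Therefore
$$\mathbb E\operatorname{Re}(\bar\zeta_0\zeta)\ge1-C\varepsilon.$$
The same holds for $\zeta'=(\Sigma_i-w)/(\Sigma_i-\bar w)$, with the same $\zeta_0$. It follows that
$$\mathbb E\big(|\zeta-\zeta'|^2+1-|\zeta'|\big)\le C\varepsilon.$$

If $|\Sigma-\operatorname{Re}w|\le\lambda_{i-1}$, then $|1-\zeta|\ge1$. Near such points the inverse Möbius map is $C\lambda_{i-1}$-Lipschitz, and it sends the unit circle to $\mathbb R$. Thus $|\zeta-\zeta'|+1-|\zeta'|\le c$ implies $|\Sigma-\operatorname{Re}\Sigma_i|\le\lambda_i$. This proves (7.2).

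*Conclusion.* By Theorem 6.4, $p_m\to0$. With probability tending to one,
$$\|\hat Gu\|^2_{\Lambda_{3L}^c}\le\operatorname{Im}\Sigma\le2L^{5-n'}.$$
Now choose $u$ uniformly on the real unit sphere. For any operator $X$ on $\ell^2(\Lambda_{2L})$, $\|Xu\|\ge L^{-2}\|X\|$ except with probability $C/L$. By symmetry of $\hat G$, we obtain $\|\mathbf 1_{\Lambda_{2L}}\hat G\mathbf 1_{\Lambda_{3L}^c}\|\le L^{-n-1}$ with probability tending to one. The identity $\varphi=\hat G(T+z)\varphi$ gives (7.1).

*The case $\min|\hat t|\ge1$.* After a change of sign, $T\ge1$. Let $\Pi$ be the spectral projection of $T$ onto $[1,1+L^{-1/2}]$. Since $\hat t$ is analytic and nonconstant, $\Pi_{xx}\le CL^{-c}$. The matrix Hoeffding inequality [Tr] gives $\|\Pi V\mathbf 1_{\Lambda_{3L}}\Pi\|\le\frac12$, except with probability $CL^2\exp(-cL^c)$.

For $\varphi$ supported in $\Lambda_{3L}$, we then have
$$\langle\varphi,(1+V)\varphi\rangle\ge\tfrac14\|\Pi\varphi\|^2-2\|\Pi^\perp\varphi\|^2,\qquad\langle\varphi,(T-1)\varphi\rangle\ge L^{-1/2}\|\Pi^\perp\varphi\|^2.$$
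As $1+V\ge0$, these imply $H_{\Lambda_{3L}}\ge L^{-1/2}/16$. The Combes–Thomas estimate gives (7.1). ∎

### 7.2. Iteration

The next lemma is a form of the first bootstrap step of [FK, GK]. We state it so that it also covers the transmission problem.

Consider a translation-covariant family of random symmetric matrices $\mathcal A_\Lambda$, indexed by squares, each depending only on the variables in $\Lambda$. Assume that, for $\Lambda'\subset\Lambda$,
$$|\mathcal A_\Lambda(x,y)|\le Ce^{-c|x-y|},\qquad|(\mathcal A_\Lambda-\mathcal A_{\Lambda'})(x,y)|\le Ce^{-c\operatorname{dist}(x,\Lambda'^c)}\quad(x,y\in\Lambda'),\tag{7.3}$$
$$\mathbb P\{\|\mathcal A_\Lambda^{-1}\|>K\}\le C|\Lambda|^2/K.\tag{7.4}$$
Put $p=100$. Call $\Lambda=\Lambda_{4L}$ *good* if $\|\mathcal A_\Lambda^{-1}\|\le L^p$ and $|\mathcal A_\Lambda^{-1}(x,y)|\le L^{-10p}$ for $x\in\Lambda_{2L}$, $y\notin\Lambda_{3L}$.

**Lemma 7.2.** *There is $L_0\in3\mathbb N$, which can be taken arbitrarily large and depends only on $T$ and the constants in (7.3)–(7.4), with the following property. If*
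$$\|\mathbf 1_{\Lambda_{3L_0}}(\mathcal A_{\Lambda_{4L_0}}-H_{\Lambda_{4L_0}})\|\le L_0^{-12p},\tag{7.5}$$
*then $\Lambda_{4L}$ is good with probability at least $1-L^{5-p}$ for $L=70^kL_0$ and all large $k$.*

*Proof.* Let $q_L$ be the probability of failure. Apply (7.1), with $n=12p$, to $\mathcal A_\Lambda^{-1}\delta_y$. Together with (7.4) and (7.5), this makes $q_{L_0}$ as small as we wish.

Let $L'=70L$ and $\varphi=\mathcal A_{\Lambda_{4L'}}^{-1}\delta_y$, with $y\notin\Lambda_{3L'}$. Put $\rho_j=2L'+7jL$ for $0\le j\le10$. Outside an event of probability $C_0q_L^2+CL^{4-p}$, with $C_0$ absolute, the following hold:

- no two disjoint translates of $\Lambda_{4L}$ by $L\mathbb Z^2$ inside $\Lambda_{4L'}$ are bad;
- the inverses on $\Lambda_{4L'}$ and on every $\Lambda_{\rho_j}$ have norm at most $L'^p$.

On a square $\Lambda'\not\ni y$, (7.3) expresses $\mathcal A_{\Lambda'}\varphi$ through the values of $\varphi$ within $L$ of $\partial\Lambda'$. The result is supported in the same layer, up to an error $e^{-cL}$.

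For at least four $j\le9$, this layer for $\Lambda_{\rho_j}$ is covered by the inner parts of good squares. Use the identity first on $\Lambda_{\rho_j}$ and then on those squares:
$$\max_{\Lambda_{\rho_j}}|\varphi|\le L^{-8p}\max_{\Lambda_{\rho_{j+1}}}|\varphi|+e^{-cL}.$$
Hence $\Lambda_{4L'}$ is good. Thus $q_{L'}\le C_0q_L^2+CL^{4-p}$, and the claim follows. ∎

### 7.3. Proof of Theorem 2.1

The matrices $\mathcal A_\Lambda=H_\Lambda$ satisfy (7.3)–(7.5). Put $s=\frac18$ and $\bar t_n=A_0e^{-\gamma_0|n|}$.

We use the criterion of [ASFH, Theorem 1.2], in the form for exponentially decaying hopping given in Section 3 of that paper. For the uniform law, (2.2) holds for all regions if one finite $\Lambda\ni0$ satisfies
$$\Big(1+C\sum_{x\in\Lambda,\,y\notin\Lambda}\bar t_{x-y}^{\,s}\Big)^2\sum_{x\in\Lambda,\,y\notin\Lambda}\bar t_{x-y}^{\,s}\,\mathbb E|H_\Lambda^{-1}(0,x)|^s<1.\tag{7.6}$$

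Take $\Lambda=\Lambda_{4L}$ from Lemma 7.2. The a priori bound $\mathbb E|H_\Lambda^{-1}(0,x)|^{2s}\le C$ [ASFH, Lemma 2.1] gives
$$\mathbb E|H_\Lambda^{-1}(0,x)|^s\le L^{-10ps}+CL^{(5-p)/2}\qquad(x\notin\Lambda_{3L}).$$
The other sites contribute $O(e^{-cL})$, and the prefactors are $O(L^3)$. So (7.6) holds for large $L$.

The same a priori bound makes the left side of (7.6) continuous in $T$. One square and one margin therefore work on a neighbourhood of $T$, which gives the uniformity.

Finally, apply (2.2) to $(T-E)/w$ for $E$ in a compact interval containing the spectrum. The correlator bound follows from [Ai; ASFH, Appendix A] on letting $\Lambda$ increase to $\mathbb Z^2$. ∎

# Part II. Resonator crystals

## 8. The capacitance operator and finite clusters

We apply Theorem 2.1 at each fixed positive energy and then use the material averaging of [AFJQU].

**Theorem 8.1.** *For every $W>0$ and $E_0>0$, the operator $H_\varpi$ satisfies (1.2). Almost surely, $\ell^2(\mathbb Z^2)$ has an orthonormal basis of exponentially decaying eigenfunctions of $H_\varpi$.*

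*Proof.* By [AFJQU, Sections 3.2–3.3], $\mathsf C$ is convolution by a real, even, exponentially decaying sequence. Its symbol vanishes only at the origin of the torus, so it is not constant in any direction. For $E>0$,
$$\mathsf C-EM=\tfrac{EW}2(T_E+V),\qquad T_E=\tfrac2{EW}\big(\mathsf C-E(1+\tfrac W2)\big),\qquad V_n=1-2\xi_n.\tag{8.1}$$
Thus $T_E$ satisfies (2.1), and (2.2) holds uniformly for $E$ in compact subsets of $(0,\infty)$.

For $I\Subset(0,\infty)$, the resampling argument of [AFJQU, Section 6.3] bounds the correlator of the truncated operator by
$$\mathbb E\mathcal Q_\Lambda(x,y;I)\le C\sup_{E\in I}\mathbb E|(\mathsf C-EM)_\Lambda^{-1}(x,y)|^{1/8}\le Ce^{-c\operatorname{dist}_\Lambda(x,y)}.\tag{8.2}$$
That argument uses no symmetry of $D$. Letting $\Lambda$ increase to $\mathbb Z^2$ as in [AFJQU, Section 6.5] gives (1.2), since $H_\varpi$ is bounded. It also gives an exponentially decaying eigenbasis in $(E_0,\infty)$.

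Let $E_0\downarrow0$. Zero is not an eigenvalue, because $\ker\mathsf C=\{0\}$. ∎

Let $\Omega$ be a bounded Lipschitz domain containing $N\asymp\varepsilon^{-2}$ cells of size $\varepsilon$. Let $H^f$ be the random finite capacitance matrix of this cluster [AFJQU, Section 13].

**Corollary 8.2.** *Fix $W,E_0,p>0$. With probability at least $1-CN^{-p}$, all but $O(\varepsilon^{-1}\log(1/\varepsilon))$ normalised modes of $H^f$ with energy above $E_0$ have squared mass at most $N^{-p}$ outside a ball of radius $O(\varepsilon\log(1/\varepsilon))$.*

*Proof.* Theorems 15.1 and 15.3 of [AFJQU] derive this conclusion from (8.2) with $|x-y|$ in place of $\operatorname{dist}_\Lambda$. Their proof uses that bound for two facts about modes of the truncated matrix. A mode centred at depth greater than $C\log N$ has polynomially small mass beyond distance $C\log N$ from its centre. Every other mode has polynomially small mass outside a boundary layer of width $C'\log N$. In both cases the sites concerned are at $\operatorname{dist}_\Lambda$ at least $C\log N$ from the centre. Hence (8.2) suffices. ∎

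## 9. The full transmission problem

We reduce (1.1) exactly to a family of matrices to which Lemma 7.2 applies uniformly in the contrast. The operator $\mathcal L_\delta$ is self-adjoint on $L^2(\mathbb R^2;\varrho\,dx)$.

**Theorem 9.1.** *Let $W>0$ and let $I\subset(0,\infty)$ be compact. There is $\delta_0>0$ such that, for every $0<\delta<\delta_0$, the spectrum of $\mathcal L_\delta$ in $I$ is almost surely pure point, with exponentially decaying eigenfunctions. Moreover, for every $n$,*
$$\mathbb E\sup_{|f|\le1}\big\||x|^nf(\mathcal L_\delta)\mathbf 1_I(\mathcal L_\delta)\mathbf 1_Y\big\|_2^2<\infty.$$

The last bound includes the wave evolution $f(E)=\cos(tv_r\sqrt{\delta E})$.

*Proof.* *Step 1: exact reduction.* Fix $E_0\in I$, and let $E$ be close to $E_0$. For a square $\Lambda$, let $\mathcal L_\Lambda$ be the Dirichlet restriction of $\mathcal L_\delta$ to the union of its cells. On $H^1_0$ of this union, put
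$$\mathfrak a(u)=|D|^{-1}\int\big(a_\delta|\nabla u|^2-E\varrho|u|^2\big).$$
If $u$ has mean zero on every $D_n$, the Poincaré inequalities on $Y$ and $D$ give
$$\int|u|^2\le C\int|\nabla u|^2,\qquad\int\varrho|u|^2\le C\delta\int a_\delta|\nabla u|^2.$$
So $\mathfrak a$ is coercive on this subspace, uniformly for small $\delta$. Let $U_n$ minimise $\mathfrak a$ among functions with mean one on $D_n$ and mean zero on the other resonators. Define
$$\mathcal A_\Lambda(n,n')=\tfrac2{E_0W}\,\mathfrak a(U_n,U_{n'}).$$

Multiplication by a function that is constant on each resonator preserves the mean-zero subspace. The gradient of such a function is supported where $a_\delta=1$. Testing with exponential weights of this kind shows that the local energy of $U_n$ decays exponentially away from $n$, uniformly in $\delta$ and $\Lambda$. The same holds for the resolvent $R_0$ of the problem on the mean-zero subspace. Cutting off $U_n$ near the boundary of a smaller square now gives (7.3).

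Block elimination gives
$$(\mathcal L_\Lambda-E)^{-1}=R_0+\frac2{E_0W|D|}\sum_{n,n'}U_n\,\mathcal A_\Lambda^{-1}(n,n')\,\langle U_{n'},\cdot\rangle_\varrho.\tag{9.1}$$

*Step 2: the Wegner estimate.* Increase every $m_n$ by $t$. By Jensen's inequality, $\mathfrak a(u)$ decreases by at least $Et\sum|q_n|^2$, where $q_n$ is the mean of $u$ on $D_n$. Every eigenvalue of $\mathcal A_\Lambda$ therefore decreases at a speed bounded below. Hence (2.6) gives (7.4), uniformly in $\delta$. By (9.1),
$$\mathbb P\{\operatorname{dist}(E,\operatorname{spec}\mathcal L_\Lambda)\le\epsilon\}\le C_\delta|\Lambda|^2\epsilon.\tag{9.2}$$

*Step 3: the initial scale.* Choose a large $L_0$ in Lemma 7.2 for $T=T_{E_0}$ from (8.1). This choice does not depend on $\delta$.

For fixed $\Lambda$, monotone convergence of the forms as $\delta\downarrow0$ shows that $\frac{E_0W}2\mathcal A_\Lambda$ tends to $\mathsf C^D_\Lambda-EM_\Lambda$, uniformly in the material factors. Here $\mathsf C_\Lambda^D$ is the static capacitance matrix with a grounded outer boundary. By the cutoff argument of Step 1, its rows differ from those of $\mathsf C$ by $Ce^{-c\operatorname{dist}(n,\Lambda^c)}$.

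Thus (7.5) holds for $E$ in a neighbourhood of $E_0$ and all sufficiently small $\delta$. Finitely many such neighbourhoods cover $I$. This defines $\delta_0$.

*Step 4: conclusion.* Fix $\delta<\delta_0$ and $E\in I$. Let $\chi_{\rm in}$ be the indicator of the middle third of a square, and $\chi_{\rm out}$ that of its boundary belt. By Lemma 7.2 and (9.1), along a sequence of squares of side $8L\to\infty$,
$$\mathbb P\{\|\chi_{\rm out}(\mathcal L_\Lambda-E)^{-1}\chi_{\rm in}\|\le(8L)^{-5}\}\longrightarrow1.\tag{9.3}$$

We apply the bootstrap multiscale analysis of [GK, Section 3]. Its probabilistic hypotheses in dimension $d$ are a Wegner estimate with volume exponent $b$, and a bound of the form (9.3) with exponent greater than $bd$ and probability greater than $1-841^{-d}$ at one sufficiently large scale. It yields pure point spectrum, exponential decay of eigenfunctions, and the stated moment bound on a neighbourhood of $E$.

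Its structural hypotheses are independence at a distance, the Simon–Lieb and eigenfunction decay inequalities, an eigenvalue count, and a generalised eigenfunction expansion. The first is immediate. The others hold for $\varrho^{1/2}\mathcal L_\delta\varrho^{-1/2}$, a second-order classical wave operator with coefficients bounded above and below [KK].

Since $b=d=2$, (9.2) and (9.3) complete the proof. ∎

## 10. Concluding remarks

The planar capacitance operator has no mobility edge at any disorder strength. Its localisation persists for the acoustic equation at small fixed contrast. Reciprocity enters through Lemma 2.2, and the logarithmic capacity of the plane through Proposition 6.3.

The proof gives no useful bound on the localisation length, and $\delta_0$ depends on $W$ and $I$. It does not treat frequencies tending to zero at fixed contrast, the higher bands, or the exceptional modes of a finite cluster. The interior spectral type of the three-dimensional crystal is also not addressed.
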